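# The chain partition conjectures of Griggs and Füredi hold for all large $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all sufficiently large $n$, we determine the possible lists of chain sizes in a partition of the Boolean lattice $B_n$ into chains. They are exactly the lists dominated by that of the symmetric chain decomposition, as conjectured by Griggs in 1988. In particular, $B_n$ has a partition into $\binom n{\lfloor n/2\rfloor}$ chains whose sizes differ by at most one, as conjectured by Füredi in 1985.

## 1. Introduction

Let $B_n$ be the lattice of subsets of $[n]$ and $L_j$ its $j$-th level. Put $N_j=\binom nj$ and $M=N_{\lfloor n/2\rfloor}$. The *type* of a chain partition is the weakly decreasing list of its chain sizes.

De Bruijn, Tengbergen and Kruyswijk [1] partitioned $B_n$ into $M$ symmetric chains. Loeb, Damiani and D'Antona [7] review this construction and apply it to the partition lattice. Its type $\sigma$ is conjugate to the sorted list of the $N_j$. Any $k$ chains cover at most $\sum_j\min(k,N_j)=\sigma_1+\dots+\sigma_k$ sets. Hence every type $\mu$ is *dominated* by $\sigma$:
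$$\mu_1+\dots+\mu_k\le\sigma_1+\dots+\sigma_k\quad\text{for all }k.$$
Griggs [3, Problem 3] conjectured that this is the only restriction. A special case is the earlier conjecture of Füredi [2] that $B_n$ has a partition into $M$ chains whose sizes differ by at most one.

**Previous results.** The average size of $M$ chains partitioning $B_n$ is $2^n/M\sim\sqrt{\pi n/2}$. Hsu, Logan, Shahriari and Towse [4] found such a partition with sizes between about $\frac12\sqrt n$ and $O(\sqrt{n\log n})$. Tomon [14] improved this to sizes between $0.8\sqrt n$ and $O(\sqrt n)$. The best previous result is due to Sudakov, Tomon and Wagner [12]: all but an $n^{-1/8+o(1)}$ fraction of the $M$ chains can have size $(1+O(n^{-1/16}))2^n/M$.

Another case of Griggs's conjecture asks that all chains but one have a given size $c$. Lonc [8] proved this for fixed $c$ and large $n$, and Tomon [15] proved it for $c$ up to a small constant times $\sqrt n$. Stanley [11] proposed approaching the full conjecture through Schur positivity. The analogous statement fails for general distributive lattices [6] and for general normalized matching posets [5].

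**Theorem 1.** *There is $n_0$ such that for every $n\ge n_0$ and every partition $\mu$ of $2^n$, the lattice $B_n$ has a chain partition of type $\mu$ if and only if $\mu$ is dominated by $\sigma$.*

**Corollary 2.** *For $n\ge n_0$, the lattice $B_n$ has a partition into $M$ chains, each of size $\lfloor 2^n/M\rfloor$ or $\lceil 2^n/M\rceil$. For every positive integer $c\le 2^n/M$, it has a partition into chains of size $c$ and at most one smaller chain.*

Both types are dominated by every partition of $2^n$ with $M$ parts, so the corollary follows. Our $n_0$ is very large, and we do not settle the conjectures for $n<n_0$.

**Outline.** A $0/1$ matrix prescribes which chain meets which level. We first embed the few chains that meet the outermost levels. The others are grown from the middle outwards, following Ryser's greedy rule. Under this rule, the chains meeting a given level form at most three classes of interchangeable chains. Small classes advance randomly. Large classes share out the rest of the level and reach it by perfect matchings. A pseudorandomness invariant keeps the process going.

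Random subdivision of levels was used in [12]. We also borrow repeated halving from discrepancy theory, and Molloy and Reed's device of writing a random variable as a difference of certifiable ones [9]. The matching lemma passes from expansion in links to global expansion, in the spirit of Garland's method.

**Conventions.** Throughout, $n$ is large and all asymptotic estimates are uniform. We write $x+s$ for $x\cup\{s\}$ and $x-s$ for $x\setminus\{s\}$. For a weighting $f$, we write $f(S)=\sum_{a\in S}f(a)$. Fix
$$d=1000,\qquad D_0=\lceil n^{1/20}\rceil,\qquad D_1=\lfloor n^{1/10}\rfloor,\qquad J=n-D_0,$$
$$\eta=n^{-1/50},\qquad \varepsilon_i=\eta(\log n)^{d-i},\qquad \theta=(\log n)^{-4}.$$

## 2. Two probabilistic lemmas

A function $Z\ge0$ of independent variables $\omega=(\omega_i)$ is *certifiable* if for each $\omega$ there are $\alpha_i\ge0$ with $\sum\alpha_i^2\le2Z(\omega)$ and
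$$Z(\omega')\ge Z(\omega)-\sum_{i:\,\omega_i'\ne\omega_i}\alpha_i\quad\text{for all }\omega'.$$
Sums of independent $[0,1]$-valued variables are certifiable. Talagrand's convex distance inequality [13] gives $\mathbb P(Z\le a)\,\mathbb P(Z\ge b)\le e^{-(b-a)^2/(8b)}$ for $0\le a<b$. Take $a$ or $b$ to be a median, and integrate to compare the median with the mean. This gives an absolute constant $K$ with
$$\mathbb P\big(|Z-\mathbb EZ|>K(\sqrt{\lambda\,\mathbb EZ}+\lambda)\big)\le e^{-\lambda}\qquad(\lambda\ge1).\tag{1}$$

We consider finite families of weightings $f$ with values in $[0,1]$, each with a parameter $\lambda_f\ge\log^2n$. Such a family is *admissible* if, for each underlying variable or element, the sum of $e^{-\lambda_f}$ over the weightings that involve it is at most $n^{O(1)}e^{-\log^2n}$.

**Lemma 3.** *Let $\xi_e$ be finitely many $0/1$ functions of independent variables, each depending on at most $n$ variables and having mean at least $n^{-2}$. Take an admissible family of weightings $f$ of the $\xi_e$. Suppose that every $[0,1]$-weighted sum of the $\xi_e$ in the support of a single $f$ is certifiable. Then, with positive probability, every sum $\sum_ef(e)\xi_e$ differs from its mean $m$ by at most*
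$$O(\sqrt{\lambda_fm}+\lambda_f)+n^{-50}m.$$

*Proof.* Put $\kappa=e^{-\frac12\log^2n}$. For $l\ge0$, let $Z_{f,l}$ be the sum of $2^lf(e)\xi_e$ over those $e$ with $2^{-l-1}<f(e)\le2^{-l}$. It depends on a set $V$ of variables with $|V|\le2n^3\,\mathbb EZ_{f,l}$.

Declare the event in (1), for $Z_{f,l}$ and $\lambda=\lambda_f+l+\kappa|V|$, to be bad. Assign it the number $x=e^{-\lambda_f-l}$. Its probability is at most $xe^{-\kappa|V|}$. By admissibility, this is at most $x\prod(1-x')$, where the product is over the bad events sharing a variable with it. By the asymmetric Lovász local lemma, with positive probability no bad event occurs.

The term $\kappa|V|$ adds at most $n^{-50}\mathbb EZ_{f,l}$ to the deviation. Multiply the deviations by $2^{-l}$ and sum, using $\mathbb EZ_{f,l}\le2^lm$. ∎

**Lemma 4.** *Given an admissible family of weightings of a set $C$ with $|C|\le2^{n+1}$, there is a linear order on $C$ such that every interval $I$ and every $f$ satisfy*
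$$|f(I)-m_I|\le O(\sqrt{\lambda_fm_I}+\lambda_f)+n^{-30}m_I,\qquad\text{where } m_I=f(C)|I|/|C|.$$

*Proof.* Halve $C$ repeatedly, down to single elements. To halve a block $B$, pair up its elements, leaving at most one over, and choose a random element of each pair for the first half. By Lemma 3, we can ensure that both halves $H$ satisfy
$$|f(H)-\rho f(B)|\le O(\sqrt{\lambda f(B)}+\lambda)+n^{-50}f(B)$$
for every $f$, where $\lambda=\lambda_f$ and $\rho=|H|/|B|\in[\frac13,\frac23]$. Order $C$ so that all blocks are intervals.

We claim that, for a large constant $K_1$, blocks at depth $i\le n+1$ satisfy
$$|f(B)-m_B|\le K_1(\sqrt{\lambda m_B}+\lambda)+in^{-40}m_B.$$
Indeed, this bound gives $f(B)\le3K_1(m_B+\lambda)$. On passing to $H$, its first term contributes at most $\sqrt{2/3}\,K_1(\sqrt{\lambda m_H}+\lambda)$. The new error is at most $O(\sqrt{K_1})(\sqrt{\lambda m_H}+\lambda)+n^{-40}m_H$. So the claim follows by induction.

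Let $i_0\ge0$ be least with $2^{-i_0}f(C)\le\lambda$. An interval consists of at most two blocks of each depth $i\le i_0$, and parts of at most two blocks of depth $i_0$. These parts contribute $O(\lambda)$ to both $f(I)$ and $m_I$. The whole blocks have $m_B=2^{-i}f(C)+O(1)$, so their main error terms sum geometrically. ∎

## 3. A matching lemma

A set of *agents at level $j$* is a finite set $X$ with positions $x_a\in L_j$ for $a\in X$. Positions need not be distinct. Write $X(v)=|\{a\in X:x_a\subseteq v\}|$. We regard a subset of a level as a set of agents in the obvious way.

**Lemma 5.** *Let $(n-1)/2\le j<J$ and $D=n-j$. Let $X$ be a set of agents at level $j$ and let $Y\subseteq L_{j+1}$, with $|X|=|Y|=pN_{j+1}>0$. Assume the following.*

- **(M1)** *$X(y)=(1+o(1))pD$ for $y\in L_{j+1}$, and $Y(z)=(1+o(1))p(j+2)$ for $z\in L_{j+2}$.*
- **(M2)** *Each $x\in L_j$ lies in $(1+o(1))pD$ members of $Y$. For $y\in L_{j+1}$ and $s\notin y$, there are $(1+o(1))p^2D$ agents $a\in X$ with $x_a\subset y$ and $x_a+s\in Y$.*
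- **(M3)** *For $S\subseteq z\in L_{j+2}$, at most $\frac{pD}{j+1}\binom{|S|}2+o(p^2D|S|)$ agents $a\in X$ have $z\setminus S\subseteq x_a\subset z$. For $S\subseteq u\in L_{j+3}$, at most $p\binom{|S|}2+o(pn|S|)$ sets $y\in Y$ have $u\setminus S\subseteq y\subset u$.*
- **(M4)** *For $v\in L_{j+d+1}$, each of $X(v)$ and $Y(v)$ is $1+o(1/D)$ times its average over that level.*

*Then there is a bijection $a\mapsto y_a$ from $X$ to $Y$ with $x_a\subset y_a$ for all $a$.*

*Proof.* Fix $T\subseteq Y$, with indicator function $\chi$. Let $d_a$ be the number of members of $Y$ containing $x_a$, and let $t_a$ be the fraction of these that lie in $T$. Put $\Psi=\sum_at_a(1-t_a)$. At most $\sum t_a^2=\sum t_a-\Psi$ agents have all their neighbours in $T$. By Hall's theorem, it suffices to prove
$$\Big|\sum_at_a-|T|\Big|\le o(1)\Psi.\tag{2}$$

For $z\in L_{j+2}$, let $G(z)\in\{0,1\}$ be a majority value of $\chi$ on the members of $Y$ contained in $z$. For $y\in L_{j+1}$, let $F(y)$ be the average of $G$ over the $D-1$ sets covering $y$. Put
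$$\Gamma=\sum_{y\in Y}|F(y)-\chi(y)|,\qquad \Phi=\sum_{y\in L_{j+1}}F(y)(1-F(y)).$$

*Step 1: $\Gamma\le4\Psi$.* For $z\in L_{j+2}$, form a multigraph on the vertex set $z$, with an edge $z\setminus x_a$ for each agent with $x_a\subset z$. Let
$$V=\{s\in z:z-s\in Y\},\qquad S_z=\{s\in V:\chi(z-s)\ne G(z)\}.$$
By (M1), $|S_z|\le(\frac12+o(1))p(j+2)$. By (M2), every vertex sends $(1+o(1))p^2D$ edges to $V$. By (M3), twice the number of edges inside $S_z$ is at most $(\frac12+o(1))p^2D|S_z|$. Hence at least $p^2D|S_z|/3$ edges join $S_z$ to $V\setminus S_z$.

Sum over $z$, using $\sum_z|S_z|=(D-1)\Gamma$. We obtain
$$\sum_ad_a^2\,t_a(1-t_a)\ge p^2D(D-1)\Gamma/3.$$
Since $d_a=(1+o(1))pD$, the claim follows.

*Step 2: $p\Phi\le3\Gamma$.* For $u\in L_{j+3}$, form the graph on $u$ with edges $u\setminus y$ for $y\in Y$, $y\subset u$. Partition $u$ according to the value of $G(u-s)$, and let $S$ be the smaller part. By (M1) and (M3), at least $p(j+3)|S|/3$ edges cross the partition. So at least a fraction $p/3$ of the crossing pairs are edges. Summing over $u$ and dividing by $(D-1)^2$ gives
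$$\sum_{y\in Y}F(y)(1-F(y))\ge p\Phi/3.$$
The left side is at most $\Gamma$.

*Step 3: proof of (2).* Let $\ell(y)=\sum_{a:\,x_a\subset y}1/d_a=1+o(1)$. Then
$$\sum_at_a-|T|=\sum_{y\in Y}(\ell(y)-1)\chi(y)=\sum_{y\in Y}(\ell(y)-1)F(y)+o(\Gamma).$$
For $s\notin x_a$, put $c_a(s)=(D/d_a)\mathbf 1_Y(x_a+s)-1$. The last sum above equals $\Sigma_1+\Sigma_2$, where
$$\Sigma_1=\frac1D\sum_a\sum_{s\notin x_a}c_a(s)F(x_a+s),\qquad \Sigma_2=\frac1D\sum_a\sum_{s\notin x_a}F(x_a+s)-\sum_{y\in Y}F(y).$$
By Steps 1 and 2, it suffices to show that both are $o(p\Phi)$.

Since $\sum_sc_a(s)=0$, summing over ordered pairs of distinct $s,s'\notin x_a$ gives
$$\sum_{s\ne s'}c_a(s)\big(G(x_a+s+s')-F(x_a+s')\big)=D\sum_sc_a(s)F(x_a+s).$$
Therefore
$$\Sigma_1=\frac1{D^2}\sum_{y\in L_{j+1}}\sum_{s\notin y}\big(G(y+s)-F(y)\big)\sum_{a:\,x_a\subset y}c_a(s).$$
The innermost sum is $o(pD)$ by (M1) and (M2). Also $\sum_{s\notin y}|G(y+s)-F(y)|=2(D-1)F(y)(1-F(y))$. Thus $\Sigma_1=o(p\Phi)$.

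Next put $\varphi(z)=X(z)/\bar X-Y(z)/\bar Y$, where the bars denote averages over $L_{j+2}$. Then $\Sigma_2=|Y|\,\mathbb E[\varphi(z)G(z)]$ for uniform $z\in L_{j+2}$. The function $\varphi$ has mean zero and is $o(1)$ by (M1). By (M4), its average over the subsets of any $v\in L_{j+d+1}$ is $o(1/D)$.

Join two members of $L_{j+2}$ if they differ by one exchange. The fraction $I$ of edges whose ends have different values of $G$ satisfies $I\le3\Phi/N_{j+1}$. If a random pair has a permutation-invariant distribution and distance at most $r$, then $G$ differs on it with probability at most $rI$. To see this, condition on the distance and take a uniformly random shortest path; each of its edges is uniformly distributed.

Choose $v\in L_{j+d+1}$ uniformly, and let $z,z'$ be independent uniform $(j+2)$-subsets of $v$. Let $z''\in L_{j+2}$ be uniform and independent of these. Then
$$\mathbb E[\varphi(z)G(z)]=\mathbb E[\varphi(z)(G(z)-G(z'))]+\mathbb E[\varphi(z)(G(z')-G(z''))].$$
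The first term is $o(1)\cdot dI$. Conditioning on $v,z',z''$ shows that the second is $o(1/D)\cdot DI$. Hence $\Sigma_2=o(|Y|I)=o(p\Phi)$. ∎

## 4. The extreme levels and the schedule

Fix $\mu$ dominated by $\sigma$. The Gale–Ryser theorem [10] says that a $0/1$ matrix with given row and column sums exists whenever the row sums are dominated by the conjugate of the column sums. So there is a $0/1$ matrix with row sums $\mu_i$ and columns $0,\dots,n$, in which column $j$ has sum $N_j$. A row *uses* level $j$ if it has a $1$ in column $j$.

Levels outside $[D_0,J]$ are *extreme*. Let $R$ be the set of rows that use an extreme level.

**Lemma 6.** *We have $|R|\le3N_{D_0-1}$. The rows of $R$ can be assigned disjoint chains, each meeting exactly the levels that its row uses, such that the sets $O_j\subseteq L_j$ covered by these chains satisfy the following.*

- **(O1)** *For $(n-1)/2\le j\le J$, every $(j+1)$-set contains at most $2\sqrt n$ members of $O_j$, and every $(j-1)$-set lies in at most $\log^3n$ members of $O_j$. The same holds for the family of complements of the members of $O_{n-j}$.*
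- **(O2)** *For $D_1\le j\le n-D_1$, distinct $x,y\in O_j$ satisfy $|x\setminus y|\ge20$.*

*Proof.* We give each row $a\in R$ a maximal chain and retain only the levels that it uses. At stage $i$ we choose disjoint $i$-sets $P_a$ and $Q_a$, extending the previous ones. The chain will contain $P_a$ and $[n]\setminus Q_a$.

*Stages $i<D_0$.* A row enters at the first stage $i$ at which it uses level $i$ or $n-i$. Its earlier sets are irrelevant. We maintain two properties:

- Each set occurs at most three times as a $P_a$, and at most three times as a $Q_a$.
- Rows using level $i$ have distinct sets $P_a$, and rows using level $n-i$ have distinct sets $Q_a$.

Stage $0$ is trivial. At stage $i\ge1$ there are at most $3N_{i-1}=o(N_i)$ old rows. Each has at least $n-2i$ ways to extend $P_a$ while avoiding $Q_a$, and each $i$-set is available to at most $3i$ rows. By Hall's theorem, we can choose distinct extensions. Then do the same for the $Q_a$.

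Let $\mathcal P$ consist of the $i$-sets that are not $P_a$ for any old row using level $i$. Define $\mathcal Q$ likewise for level $n-i$. Both families have size $(1-o(1))N_i$, and each $i$-set intersects only $o(N_i)$ others. By Hall's theorem, the disjointness graph between $\mathcal P$ and $\mathcal Q$ has a matching covering the smaller side. Give distinct edges of this matching to the new rows that use both levels.

Fix a permutation $\psi$ of $L_i$ with $\psi(P)\cap P=\emptyset$ for all $P$. It exists because the disjointness graph is regular. Give each new row using only level $i$ its own remaining $P\in\mathcal P$, together with $Q=\psi(P)$. Treat new rows using only level $n-i$ symmetrically. Both properties are preserved. In particular, $|R|\le3N_{D_0-1}=e^{o(D_1)}$.

*Stages $D_0\le i\le D_1$.* Apply Lemma 3 to a random subset of $L_i$ of density $n^{-1/2}$, with $\lambda=\log^2n$. We obtain $\mathcal Z_i\subseteq L_i$ such that every $(i-1)$-set lies in between $\sqrt n/2$ and $2\sqrt n$ members of $\mathcal Z_i$, and every $(i+1)$-set contains at most $\log^3n$ of them.

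Each $P_a$ has at least $\sqrt n/2-D_1$ extensions in $\mathcal Z_i$ avoiding $Q_a$, and each extension is available to at most $3D_1$ rows. By Hall's theorem, the rows can be given disjoint lists of $\lceil n^{1/3}\rceil$ extensions. Each row chooses uniformly and independently from its list. Then do the same for the $Q_a$.

For two rows $a\ne b$, reveal their choices one at a time. Each choice enlarges $P_a\cap P_b$ with conditional probability at most $D_1n^{-1/3}\le n^{-1/5}$. The probability of at least $D_1/3$ enlargements is at most $4^{D_1}n^{-D_1/15}\le e^{-D_1}$. By a union bound, we may assume that after stage $D_1$ all pairs $a\ne b$ satisfy $|P_a\setminus P_b|\ge D_1/2$ and $|Q_a\setminus Q_b|\ge D_1/2$.

*The middle levels.* Complete each chain by adding the remaining $n-2D_1$ elements in uniformly random order. By the hypergeometric tail bound, with probability $1-e^{-\Omega(D_1)}$ the $\lfloor n/2\rfloor$-set of row $b$ misses at least $D_1/8$ elements of $P_a$. The symmetric statement holds for complements. A union bound gives (O2) and disjointness on these levels. Property (O1) follows from (O2) and the choice of the $\mathcal Z_i$. ∎

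These chains cover the extreme levels. For $D_0\le j\le J$, call the members of $O_j$ *obstacles*, and put $U_j=L_j\setminus O_j$. Delete the rows of $R$ and the extreme columns. The remaining column sums are $|U_j|=(1-o(1))N_j$.

List the remaining levels as $j_1,j_2,\dots$ in weakly decreasing order of $|U_j|$. For $D_0\le i\le n/2-1$ we have $N_{i+1}-N_i>|R|$, so levels nearer to $n/2$ come first. Thus $j_1$ is a middle level, and each later $j_t$ extends the interval of earlier levels at its upper or lower end. The same end is never extended three times in succession.

Say that a row is *served at step $t$* if it uses level $j_t$. Its *demand* $r_t(a)$ is the number of steps $t'\ge t$ at which it is served.

As in Ryser's algorithm, we may assume that each step serves rows of largest demand. Indeed, suppose that $a$ is served at step $t$, that $b$ is not, and that $r_t(b)>r_t(a)$. Some later step serves $b$ but not $a$, and we switch these four entries. Do this exhaustively for $t=1,2,\dots$ in turn.

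The *core* consists of the rows served at every step so far. Divide all other rows according to their current demand. These parts and the core are the *classes*.

**Lemma 7.** *The rows served at any step come from at most three classes.*

*Proof.* Once the inequality $r(c)\ge r(a)-1$ holds, it persists: in the case of equality, $c$ is served only if $a$ is.

Suppose that $a$ is served at step $t$ but was not served at some step $t'<t$. Every row $c$ served at step $t'$ had $r_{t'}(c)\ge r_{t'}(a)$, and therefore has $r_t(c)\ge r_t(a)-1$. Including $a$, this gives more than $|U_{j_t}|$ rows of demand at least $r_t(a)-1$. So the least demand $\tau$ served at step $t$ is at least $r_t(a)-1$. Hence $r_t(a)\in\{\tau,\tau+1\}$. ∎

## 5. Regular sets of agents

We describe growth upwards, at levels $(n-1)/2\le j\le J$. Growth downwards is identical after complementing all sets.

The *walk* moves from $x\in L_i$ to a uniformly random member of $U_{i+1}$ containing $x$. For $\mathcal T\subseteq L_k$ with $j\le k\le J$, let $P(x,\mathcal T)$ be the probability that the walk from $x\in L_j$ is in $\mathcal T$ at level $k$. For a set $C$ of agents at level $j$, put
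$$h_C(\mathcal T)=\sum_{a\in C}P(x_a,\mathcal T),\qquad p_k(C)=\frac{|C|}{N_k},\qquad \Delta_C(\mathcal T)=\big|h_C(\mathcal T)-p_k(C)|\mathcal T|\big|.$$

We control $\Delta_C$ on certain sets called *tests*. The *local tests* at level $k$ are the following, each with a *width* $w$.

- *Stars:* $\{x\in L_k:x\subset y\}$ for $y\in L_{k+1}$, with $w=1$.
- *Obstacle stars* (for $k<J$): $\{x\in L_k:x\subset y,\ x+s\in O_{k+1}\}$ for $y\in L_{k+1}$ and $s\notin y$, with $w=1$.
- *Cliques:* $\{x\in L_k:z\setminus S\subseteq x\subset z\}$ for $\emptyset\ne S\subseteq z\in L_{k+2}$, with $w=|S|$.

A local test is covered by $w$ stars, and its members lie in a common $(k+2)$-set. For such a test put
$$\|\mathcal T\|=w(k+1),\qquad\delta_{\mathcal T}=\eta,\qquad\Lambda_C(\mathcal T)=p_k(C)\|\mathcal T\|+w(n-k).$$

A *global test* at level $k$ consists of all $k$-subsets of some $(k+d)$-set. For these put $\|\mathcal T\|=|\mathcal T|$ and $\delta_{\mathcal T}=(n-k)^{-2}$. In all cases $|\mathcal T|\le\|\mathcal T\|$.

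Relative to the current level $j$, a test is *near* if it is local and $j\le k<j+d$. All other tests with $j\le k\le J$ are *far*.

**Definition.** A set $C$ of agents at level $j$ is *$(A,\gamma,\beta)$-regular* if
$$\begin{aligned}
\Delta_C(\mathcal T)&\le A\,\varepsilon_{k-j}\,\Lambda_C(\mathcal T)&&\text{for all near tests,}\\
\Delta_C(\mathcal T)&\le\big((\delta_{\mathcal T}+\gamma)p_k(C)+\beta\big)\|\mathcal T\|&&\text{for all far tests.}
\end{aligned}$$
Whenever regularity is a hypothesis, we assume $A\le200$ and $\gamma,\beta\le n^{-10}$.

We first check that the obstacles barely disturb the uniform distribution.

**Lemma 8.** *For every test at a level $k\in[j,J]$, we have $\Delta_{U_j}(\mathcal T)=o\big(\delta_{\mathcal T}\,p_k(U_j)\|\mathcal T\|\big)$.*

*Proof.* Let $b(x)$ be the number of obstacles covering $x$, and put $u_k(v)=h_{U_j}(\{v\})N_k/N_j$. For a uniformly random descending chain $v=v_k\supset\dots\supset v_j$, we have $u_k(v)=\mathbb E\Pi$, where
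$$\Pi=\prod_{i=j}^k\mathbf 1[v_i\notin O_i]\ \prod_{i=j}^{k-1}\frac{n-i}{n-i-b(v_i)}.$$

Suppose first that $k\le n-D_1$. By (O2), $b(v_i)\le1$ for $i<k$, so $\Pi\le n$. Call an $i$-set *marked* if it is an obstacle, or if $i<k$ and it is covered by an obstacle. If no $v_i$ is marked then $\Pi=1$. If no $v_i$ with $i\le k-10$ is marked then $\Pi\le2$.

By (O2), a set of size at most $i+10$ contains at most $n$ marked $i$-sets. Moreover, a set $v\in U_k$ contains at most two marked $(k-1)$-sets. So for $v\in U_k$, each $v_i$ is marked with probability $O(1/n)$, and with probability $O(n^{-9})$ if $i\le k-10$. Hence $u_k=1+O(1/n)$ on $U_k$.

If $v$ is instead uniform in a global test, the bound $O(n^{-9})$ holds for every $i$. So $u_k$ has average $1+O(n^{-7})$ on that test. Also $|O_j|/N_j=O(n^{-9})$. This proves the lemma for global tests with $k\le n-D_1$.

For the remaining levels, use the recursion
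$$u_{i+1}(y)=\frac1{i+1}\sum_{x\subset y}u_i(x)\frac{n-i}{n-i-b(x)}\qquad(y\in U_{i+1}).$$
By (O1), at most $2\sqrt n$ of these sets $x$ are obstacles. Also $\sum_{x\subset y}b(x)\le2\sqrt n\,(n-i)$, since each obstacle counted is counted once and lies in some $y+s$. Thus each of the at most $D_1$ remaining steps increases $\max_{U_i}|u_i-1|$ by $O(n^{-1/2})$.

So in all cases $u_k=1+O(n^{-2/5})$ on $U_k$. By (O1), $|\mathcal T\cap O_k|=O(n^{-1/2})\|\mathcal T\|$ and $|O_j|=O(n^{-1/2})N_j$. Every test not yet treated has $\delta_{\mathcal T}\ge n^{-1/5}$, so the lemma follows. ∎

To apply Section 2, associate with each test the weighting $f_{\mathcal T}(x)=c_{\mathcal T}P(x,\mathcal T)$, where

- $c_{\mathcal T}=1$ and $\lambda=w\log^2n$ for near tests;
- $c_{\mathcal T}=n^{45}/\|\mathcal T\|$ and $\lambda=n^2$ for far tests.

These weights are at most $1$. For a global test, $\|\mathcal T\|\ge n^{45}$. For a far local test, the walk must stay inside a given $(k+2)$-set during its last $d$ steps, so $P(x,\mathcal T)\le(2(d+2)/D_0)^d\le n^{-49}$.

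A given position has positive weight in at most $n^{w+O(1)}$ near tests of width $w$, and there are $e^{O(n)}$ tests altogether. Hence these weightings are admissible whenever each underlying variable concerns only $n^{O(1)}$ positions.

**Lemma 9.** *Let $C$ be a set of agents. Let $h^*(\mathcal T)\ge0$ be reference values, at most $2\Lambda_C(\mathcal T)$ on near tests and at most $2(p_k(C)+1)\|\mathcal T\|$ on far tests. Suppose that for each test, with $m=c_{\mathcal T}h^*(\mathcal T)$,*
$$|c_{\mathcal T}h_C(\mathcal T)-m|\le(\log n)^2(\sqrt{\lambda m}+\lambda)+n^{-29}m.\tag{3}$$
*Then $|h_C(\mathcal T)-h^*(\mathcal T)|$ is at most $\eta\Lambda_C(\mathcal T)$ on near tests, and at most $n^{-15}(p_k(C)+1)\|\mathcal T\|$ on far tests.*

*Proof.* For a near test, $w\le\Lambda_C(\mathcal T)/D_0$, so the right side of (3) is at most $n^{-1/40+o(1)}\Lambda_C(\mathcal T)$. For a far test it is at most $n^{-20}m+n^{24}$; now divide by $c_{\mathcal T}$. ∎

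**Lemma 10.**

*(a) An $(A,\gamma,\beta)$-regular set $C$ of at most $2^{n+1}$ agents can be split into pieces of any prescribed sizes so that each piece $C'$ is $(A+1,\ \gamma+n^{-15},\ \rho\beta+n^{-15})$-regular, where $\rho=|C'|/|C|$. If the agents have both upper and lower positions, one split achieves this on both sides.*

*(b) A disjoint union $C$ of at most three sets $C_i$, each $(A,\gamma,\beta_i)$-regular, is $(3A,\gamma,\sum\beta_i)$-regular.*

*Proof.* For (a), apply Lemma 4 to the test weightings of both sides, and take consecutive intervals as the pieces. Then apply Lemma 9 to $C'$ with $h^*=\rho h_C$, noting that $\rho\Lambda_C\le\Lambda_{C'}$. For (b), add the inequalities and use $\Lambda_{C_i}\le\Lambda_C$. ∎

## 6. Advancing by one level

**Lemma 11.** *Let $(n-1)/2\le j<J$. Suppose that agents at level $j$ are divided into pieces, each $(A,\gamma,\beta)$-regular with its own parameters. Suppose that at most three pieces are designated as served, and that their sizes sum to $|U_{j+1}|$. Then every agent can be moved to a member of $U_{j+1}$ containing its position, so that*

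- *the served agents occupy each member of $U_{j+1}$ exactly once;*
- *each piece becomes $(4,\ \gamma+n^{-15},\ \beta+n^{-15})$-regular at level $j+1$.*

*Proof.* Put $D=n-j$. Call a move of a piece $C$ *faithful* if (3) holds afterwards, with $h^*$ equal to the old $h_C$.

A faithful move leaves the piece $(1,\gamma+n^{-15},\beta+n^{-15})$-regular. For far tests this is immediate from Lemma 9. A test that is near after the move has $j+1\le k\le j+d$. Its old discrepancy is at most $200\varepsilon_{k-j}\Lambda_C$; for $k=j+d$ this follows from the far bound, since $\varepsilon_d=\eta$. By Lemma 9, its new discrepancy is at most
$$201\,\varepsilon_{k-j}\Lambda_C\le\varepsilon_{k-j-1}\Lambda_C.$$

*Unserved pieces.* Let every agent independently take one step of the walk. The expectation of the new $h_C$ is the old $h_C$, so Lemma 3 provides a faithful move.

Call a served piece *dense* if it has at least $\theta N_{j+1}$ agents, and *sparse* otherwise. At least one is dense, so at most two are sparse. For every served piece $C$ and every local test at level $j$, regularity gives
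$$\Delta_C(\mathcal T)=O(\varepsilon_0wD),\qquad\text{where }\varepsilon_0=n^{-1/50+o(1)}.\tag{4}$$
We will also use the identity $(j+1)p_j(C)=Dp_{j+1}(C)$.

*Auxiliary weightings.* To obtain (M2), we follow two kinds of weightings $g$ of $L_{j+1}$.

- For $x\in L_j$, put $g(y')=\mathbf 1[x\subset y']$. The total weight is $D$.
- For a dense piece $X$ of size $pN_{j+1}$, a set $y\in L_{j+1}$ and an element $s\notin y$, put $g(y')=|\{a\in X:x_a\subset y,\ x_a+s=y'\}|$. By (4) for stars, the total weight is $(1+o(1))pD$.

Obstacles carry an $o(1)$ fraction of each total. For the first kind this follows from (O1). For the second it follows from (4), because an obstacle star has at most $2\sqrt n$ members.

Cliques of width two are singletons, so (4) also shows that every value of $g$ is at most $H=n^{-1/100}D$. The weightings $g/H$, with $\lambda=\log^2n$, are admissible, since each $y'$ is involved in $n^{O(1)}$ of them. When Lemma 3 or Lemma 4 is applied to $g/H$, the resulting error in $g$ is at most
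$$n^{-1/200+o(1)}D=o(\theta^2D).\tag{5}$$

*Sparse pieces.* By (4), each $y\in L_{j+1}$ contains the positions of at most $3\theta D$ agents from sparse pieces. Put $q=(\log^3n)/D$. Independently, each $y\in U_{j+1}$ makes an *offer* to at most one of these agents, choosing each with probability $q$. This is possible, since the total probability is at most $3/\log n$. Each $y$ also draws an independent uniform priority in $[0,1]$. An agent accepts its offer of highest priority, with ties broken by a fixed order, and rejects the others.

Give the pairs $(a,y)$ arbitrary weights in $[0,1]$. The total weight of the offers is a sum of independent $[0,1]$-valued variables, so it is certifiable.

The total weight $Z$ of the rejected offers is also certifiable. If the offer of $y$ is rejected, let $\alpha_y$ be its weight. If it is accepted by $a$, let $\alpha_y$ be the largest weight rejected by $a$, or $0$ if there is none. Otherwise let $\alpha_y=0$. Then $\sum\alpha_y^2\le2Z$. When variables are changed, an agent's unchanged rejected offers all stay rejected if its accepted offer is unchanged. In any case, all but at most one of them stay rejected. This is the required inequality.

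The indicator of an offer or of a rejection depends on at most $n$ variables and has mean at least $q^2/2\ge n^{-2}$. We may therefore apply Lemma 3 simultaneously to:

1. the number of offers to each agent, with $\lambda=\log^2n$;
2. the total $(g/H)$-weight of the sets that make offers, for each auxiliary $g$;
3. for each sparse piece and each test relative to level $j+1$, the total weight $f_{\mathcal T}(y)$ of the offers to that piece, and the total weight of the offers it rejects.

The means in item 1 are at least $\frac12\log^3n$, so every agent receives an offer. Move each agent to the set whose offer it accepts. These sets are distinct.

In item 3, let $m$ be the expected weight after one step of the walk. Both totals have mean at most $m\log^3n$, and their difference is the accepted weight. By symmetry, an agent that receives an offer accepts a uniformly random one of its neighbours in $U_{j+1}$. It receives no offer with probability at most $e^{-\frac12\log^3n}$. So the accepted weight has mean $(1-O(n^{-100}))m$, and (3) follows. The move is faithful.

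Let $W$ be the set of members of $U_{j+1}$ not taken by sparse pieces. Then $|W|=(1-o(1))N_{j+1}$. By item 2 and (5), every auxiliary weighting satisfies $g(W)=(1-o(1))g(L_{j+1})$.

The discrepancy $\Delta_W$ is at most $\Delta_{U_{j+1}}$ plus the new discrepancies of the sparse pieces. By Lemma 8, on near tests it is at most $3\varepsilon_{k-j-1}\Lambda_W$. On far tests it is at most
$$\big((o(1)+O(\theta))\,\delta_{\mathcal T}\,p_k(W)+O(n^{-10})\big)\|\mathcal T\|\le\delta_{\mathcal T}\,p_k(W)\|\mathcal T\|,$$
because $p_k(W)\ge\frac12$ and $\delta_{\mathcal T}\ge n^{-2}$. Thus $W$ is $(3,0,0)$-regular.

*Dense pieces.* Split $W$ as in Lemma 10(a) into one set $Y$ for each dense piece $X$, with $|Y|=|X|$. Include the auxiliary weightings in this application of Lemma 4. Each $Y$ is $(4,n^{-15},n^{-15})$-regular.

We check the hypotheses of Lemma 5, with $p=|X|/N_{j+1}\ge\theta$.

- (M1) and (M3) follow from the star and clique tests for $X$ at level $j$ and for $Y$ at level $j+1$. Their errors are $O(\varepsilon_0wD)$ and $O(\varepsilon_0wn)$ respectively, and $\varepsilon_0=o(\theta^2)$.
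- (M2) holds because, by (5), every auxiliary weighting satisfies $g(Y)=(1+o(1))\,p\,g(L_{j+1})$.
- (M4) follows from the global tests for $X$ at level $j$ and for $Y$ at level $j+1$. Their relative errors are $O(D^{-2})$, since $p_j(X)\ge\theta/n$. For $X$, average over the $(j+d)$-subsets of $v$.

So Lemma 5 moves $X$ bijectively onto $Y$. Regularity depends only on the multiset of positions, so $X$ inherits the regularity of $Y$. ∎

## 7. Proof of Theorem 1

Necessity was shown in the introduction. For sufficiency, take the chains of Lemma 6 and the schedule of Section 4. Take as many agents as there are remaining rows. Each agent has an upper and a lower position. We divide the agents into classes of the same sizes as the classes of rows, without identifying individual agents with individual rows.

We maintain the following after step $t$, on each of the two sides. Every class $C$ is $(120,\ 2tn^{-15},\ \beta_C)$-regular, and $\sum_C\beta_C\le tn^{-13}$. There are at most $n$ steps, so all parameters stay within the permitted range.

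*Step 1.* Place the served agents bijectively on $U_{j_1}$. For the unserved agents, take enough copies of $U_{j_1}$, with at most $2^{n+1}$ members in all. By Lemma 8, any number of copies of $U_{j_1}$ is $(1,0,0)$-regular on both sides. Use Lemma 10(a) to cut out classes of the required sizes, and discard the surplus. Each agent's two positions initially coincide.

*Step $t\ge2$.* Perform three operations.

1. Using Lemma 10(a), split each class into pieces of the sizes dictated by the schedule. A non-core class splits into a served piece and an unserved piece. The core splits into a served piece and one unserved piece for each value of the demand. There are $O(n)$ pieces. By Lemma 7, at most three nonempty pieces are served.
2. Apply Lemma 11 on the side where level $j_t$ lies. Leave the positions on the other side unchanged.
3. Form the new classes. The new core is the served piece of the old core. The new class of demand $r$ is the union of three pieces: the unserved piece of demand $r$, the served piece of demand $r+1$, and the piece that left the core with demand $r$. Lemma 10(b) applies.

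On each side, a step increases $\gamma$ by at most $2n^{-15}$ and $\sum\beta_C$ by $O(n^{-14})$. On the side that moves, the classes end the step with $A\le12$. On the other side, $A$ becomes at most $3(A+1)$. A side rests for at most two consecutive steps, so $A$ is successively at most $12$, $39$ and $120$. The invariant is therefore maintained.

For each agent, collect the sets it occupies at the levels where it is served. Upper positions increase and lower positions decrease from a common starting set, so these sets form a chain. The served agents cover each $U_j$ exactly once. Together with the chains of Lemma 6, we have a partition of $B_n$ into chains.

It remains to check the sizes. At the end, all non-core classes of positive demand are empty. So an agent that leaves the core at step $t$ with demand $r$ is served exactly $t-1+r$ times, and an agent that never leaves is served at every step. The same holds for rows. For each pair $(t,r)$, the numbers of such agents and such rows are equal. Hence the partition has type $\mu$. ∎
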